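# Critical unknots of the Möbius energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Möbius energy has infinitely many Möbius-inequivalent critical points in the class of the unknot. This gives a negative answer to the question, going back to Freedman, He and Wang, of whether the round circle is the only critical unknot. The examples are real analytic and have dihedral symmetry. Any symmetric way of untying them must first raise their energy by a definite fraction.

## 1. Introduction

Musso and Nicolodi [MN] classified the closed critical curves of conformal arclength, the simplest local Möbius-invariant functional on space curves. Their curves are organized by finite subgroups of a maximal torus of the Möbius group. We use the same symmetric setting for the basic nonlocal functional, which is among their motivations. This is O'Hara's *Möbius energy* [O]

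$$E(K)=\iint_{K\times K}\Big(\frac1{|x-y|^2}-\frac1{d_K(x,y)^2}\Big)\,ds_x\,ds_y ,$$

where $d_K$ is distance along $K$.

Freedman, He and Wang [FHW] proved that $E$ is Möbius invariant, is minimized by round circles, and has a minimizer in every prime knot type. They proposed studying its gradient flow. A central question since then has been whether the round circle is the only critical unknot, so that the flow might untie every unknot. The previously known results are as follows.

* There is no topological obstruction. By Hatcher's proof of the Smale conjecture [Ha], the space of unknots has the homotopy type of the space of round circles. Freedman and Luo [FL] showed that an unknot invariant under a group of Möbius transformations is equivariantly isotopic to a round circle.
* Planar critical curves are circles (He [He]). The flow takes every embedded planar curve to a circle, and it converges near local minimizers (Blatt [B2, B3]).
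* Symmetric critical points exist in nontrivial knot types (Kim–Kusner [KK]). There are at least two in each nontrivial torus knot type (Blatt–Gilsbach–Reiter–von der Mosel [BGRM]).

Computer experiments on self-repelling unknots have pointed in both directions [KS, Ka]. We settle the question.

**Theorem.** *There are constants $0<c<C$ and, for infinitely many $n$, a dihedral group $D_n\subset SO(4)$ of order $2n$ and a $D_n$-invariant real-analytic unknot $K_n\subset S^3$ such that:*

1. *$K_n$ is a critical point of $E$ with respect to all variations;*
2. *$cn^2\le E(K_n)\le Cn^2$;*
3. *every smooth isotopy through $D_n$-invariant knots from $K_n$ to a round circle contains a knot of energy at least $E(K_n)+cn^2$.*

Stereographic projection gives infinitely many Möbius-inequivalent critical unknots in $\mathbb R^3$. So no gradient flow of $E$, for any choice of metric, unties all unknots. By (3), neither does any $SO(4)$-equivariant deformation along which $E$ is nonincreasing. We do not claim that $K_n$ is a local minimizer among non-symmetric curves.

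**Idea of the proof.** A fundamental arc of our knot is essentially the boundary of a long ribbon ending in a disc, so the knot is trivial. The ribbon is clasped with itself many times. This forces its images under $D_n$ to form two heavy sheets near two parallel tori. The rim of the disc lies between the sheets. It is topologically free to shrink through the inner sheet, but that sheet repels it.

As $n\to\infty$, the energy reduces to a logarithmic energy on an interval, where this trapping can be proved. We return to finite $n$ in the manner of Kohn and Sternberg [KSt], and conclude by symmetric criticality [P].

**Quoted results.** We use the following facts about $E$.

* **(F1)** A closed curve in $S^3\subset\mathbb R^4$ has the same energy as its stereographic projection from a point not on it [FHW, KS].
* **(F2)** A bound on $E(K)$ gives a bound on $\sup d_K(x,y)/|x-y|$. Curves of finite energy are tame [O, FHW].
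* **(F3)** The arclength parametrization of a curve of finite energy lies in $H^{3/2}$ [B1]. The functional $E$ is $C^1$ on the open set of injective regular curves in $H^{3/2}\cap W^{1,\infty}$ [BRS]. Its critical points, parametrized by arclength, are smooth [BRS] and real analytic [BV].

## 2. Set-up

### The averaged kernel

Write points of $S^3$ as $(\sin r\,e^{i\phi},\cos r\,e^{i\psi})$, so that the metric is $dr^2+\sin^2 r\,d\phi^2+\cos^2 r\,d\psi^2$. We call $X=(\phi,\psi)$ the *horizontal position* and $r$ the *level*. Paths are Lipschitz maps $\gamma=(X,r):[0,1]\to\mathbb R^2\times(0,\pi/2)$. Let $\nu_\gamma$ be the push-forward of spherical arclength on $\gamma$ under $r$. The mass of a measure $\mu$ is written $|\mu|$.

Let $G(r,r')$ be the average of $|x-y|^{-2}$ over the tori at levels $r$ and $r'$. Put

$$I(\mu,\mu')=\iint G\,d\mu\,d\mu',\qquad I(\mu)=I(\mu,\mu).$$

Since $G\ge1/4$, the functional $I$ is strictly increasing in $\mu$ where it is finite. It is also weakly lower semicontinuous. If the horizontal positions of $x$ and $y$ differ by $(\phi,\psi)$, then

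$$|x-y|^2=4\sin^2\tfrac{r-r'}2+4\sin r\sin r'\sin^2\tfrac\phi2+4\cos r\cos r'\sin^2\tfrac\psi2 .$$

Replacing $2\sin\frac\phi2$ and $2\sin\frac\psi2$ by $\phi$ and $\psi$ changes the reciprocal by a bounded function on $[-\pi,\pi]^2$. Integration in polar coordinates then gives, for $r,r'\in[\pi/8,3\pi/8]$,

$$G(r,r')=\frac{1}{\pi\sqrt{\sin2r\sin2r'}}\,\log\frac1{|r-r'|}+\text{a continuous function}.\tag{1}$$

### Parameters

We choose first a large real number $M$ and then a large integer $b$. Put

$$m_0(r)=M\sin r,\qquad m_1(r)=M\cos r,\qquad m_2(r)=2\pi\sin r,$$

$$F(r)=\frac{(m_0+m_1+m_2)^2+m_0^2+m_1^2}{\pi\sin 2r}.$$

The function $F$ is a positive combination of $\tan r$, $\cot r$ and $1$. Its unique minimum point $r_*$ satisfies $\tan^2r_*=2M^2/(M^2+(M+2\pi)^2)$, so $r_*\to\pi/4$ as $M\to\infty$. From now on, $m_i$ without an argument means $m_i(r_*)$. Put

$$m=m_0+m_1+m_2,\qquad \sigma_*=0.99,\qquad \kappa=\frac{m_0m_1}{m\,\sigma_*}.$$

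Let $\alpha\in(0,1)$ solve $\alpha^2+b\alpha=1$, and set

$$\beta=\pi\alpha,\qquad h=\sqrt\beta,\qquad \Lambda=\log(1/h).$$

### The groups

We use only those $n$ for which $p^2+bpn-n^2=1$ for some $0<p<n$. Every other pair of consecutive terms of the sequence $0,1,b,b^2+1,\dots$, with recurrence $t_{k+1}=bt_k+t_{k-1}$, is such a pair $(p,n)$. We have $|p/n-\alpha|\le n^{-2}$ and $p^2\equiv1 \pmod n$. Put

$$O=(0,0),\qquad P_n=\tfrac\pi n(p,1)\to P=(\beta,0),\qquad R_n=\tfrac\pi n(1,p)\to R=(0,\beta),$$

$$L_n=2P_n\mathbb Z+2\pi\mathbb Z^2=2R_n\mathbb Z+2\pi\mathbb Z^2 .$$

The maps $X\mapsto\pm X+\lambda$, with $\lambda\in L_n$, induce a dihedral group $D_n\subset SO(4)$ of order $2n$. It contains the half-turns about the vertical lines over $O$, $P_n$ and $R_n$, which we call *axes*. The half-turns at $O$ and $R_n$ generate it. Each of the regions $\{0<\psi<\pi/n\}$ and $\{0<\phi<\pi/n\}$ is a fundamental domain.

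Since $\alpha$ is a quadratic irrational, $\operatorname{dist}(k\alpha,\mathbb Z)\ge c/|k|$ for $k\neq0$. Hence every nonzero vector $2\pi(kp/n-l,\,k/n)$ of $L_n$ satisfies

$$|\lambda|\ge c\,n^{-1/2},\tag{2}$$

with $c=c(b)>0$. As $L_n$ has covolume $4\pi^2/n$, it has a fundamental cell of diameter $O(n^{-1/2})$. So the orbits of $D_n$ equidistribute uniformly in the level tori.

### The itinerary

Let $u=\lceil \kappa/(4h\Lambda)\rceil$ and $v=\lceil M/(4u\beta)\rceil$. Let $W$ be the word $((RO)^v(PO)^v)^u$, and let $\overline W$ be its reverse. The *itinerary* is the polygonal path in $\mathbb R^2$ whose vertices $x_0,\dots,x_N$ are the letters of

$$O\,R\,O\,W\ \big|\ \overline W\,O\,R ,$$

with all vertices after the bar translated by $(2\pi,0)$.

The edge at the bar has length $2\pi$ and is called *long*. All other edges have length $\beta$ and are called *short*. Edges in the $\phi$-direction have *type 0*, and edges in the $\psi$-direction have *type 1*. A vertex where the type changes is a *switch*. There are $S=4u-2$ switches, all at letters $O$. As $b\to\infty$, the short edges of each type have total length tending to $M$, and $Sh\Lambda\to\kappa$.

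We define four *families* of indices in $\{1,\dots,N-1\}$. The families $\mathcal F_P$ and $\mathcal F_R$ index the letters $P$ and $R$. For $i=0,1$, the family $\mathcal F_i$ indexes the letters $O$ adjacent to an edge of type $i$. A switch belongs to both $\mathcal F_0$ and $\mathcal F_1$.

## 3. The limit problem

A *configuration* is a path $\gamma=(X,r)$, together with numbers $a,r_P,r_0,r_1,r_R$, such that:

* $X$ traverses the itinerary monotonically, possibly with pauses;
* $r$ takes values in $[a,a+h]\subset[\pi/8,3\pi/8]$, and $r_R\ge a+h/2$;
* for each family $\mathcal F_\bullet$ and each $j\in\mathcal F_\bullet$, the level $r_\bullet$ is attained while $X$ is at the $j$-th vertex.

Let $I_*$ be the infimum of $I(\nu_\gamma)$ over all configurations. It is finite by Step 1 below. It is attained, by Arzelà–Ascoli and lower semicontinuity.

**Proposition 1.** *If $M$ is large and then $b$ is large, every minimizing configuration has the following properties.*

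1. *$|a-\pi/4|<0.01$ and $0.98h<r_1-r_0<0.995h$.*
2. *The path consists of a vertical segment between $r_0$ and $r_1$ at each switch, and one arc over each edge. Apart from the two ends of the whole path, arcs of type 0 end at level $r_0$ over $O$ and $r_P$ over $P$. Arcs of type 1 end at level $r_1$ over $O$ and $r_R$ over $R$.*
3. *Arcs of type 1 lie within $0.001h$ of level $r_1$. Arcs of type 0 have levels in $[r_0-0.001h,\ r_0+0.95h]$.*

In particular, a minimizer does not use the full thickness $h$ that it is allowed.

*Proof.* The symbols $o(1)$ and $O(\cdot)$ refer to $b\to\infty$ with $M$ fixed, uniformly over minimizers. Constants $c,C$ may depend on $M$. Constants $C_0$ are absolute.

For measures of bounded mass on $[a,a+h]$, formula (1) gives

$$I(\mu,\mu')=w\big\{(\Lambda'+o(1))\,|\mu||\mu'|+(1+O(h))\,J(\mu,\mu')\big\}.\tag{3}$$

Here $w=1/(\pi\sin2a)$, the number $\Lambda'=\Lambda+O(1)$ does not depend on the measures, and

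$$J(\mu,\mu')=\iint\log\frac h{|r-r'|}\,d\mu\,d\mu'$$

has a nonnegative kernel.

**Step 1: a competitor.** A *standard short arc* runs along its edge while its level changes linearly by $\beta/\Lambda$ and back, within $[a,a+h]$. If its two ends must have different levels, we add a vertical segment.

The *standard long arc* rises vertically from $r_0$ to $r_0+0.4h$. It then runs along the long edge while its level goes linearly to $r_0+0.6h$ and back. Finally it descends vertically to $r_0$.

Use these arcs with $a=r_*$, $r_P=r_0=a+0.005h$ and $r_R=r_1=r_0+\sigma_*h$. By (3),

$$I_*\le\Lambda\,(F(r_*)+o(1)).\tag{4}$$

Now let $\gamma$ be a minimizer and $\nu=\nu_\gamma$. Since $G\ge c\Lambda$ on $[a,a+h]^2$, we have $|\nu|\le C$.

**Step 2: short arcs have length $O(\beta)$.** For each family and each of its vertices, mark a time at which the required level is attained. Between the two marks at a switch, $r$ is monotone by minimality. So the marks cut $\gamma$ into $S$ vertical segments and $N$ arcs. We do not yet know the order of the two marks at a switch.

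At least $M/(2\beta)$ arcs join the levels $r_0$ and $r_P$. Hence $|r_P-r_0|\le C\beta$, and likewise $|r_R-r_1|\le C\beta$.

Replace one short arc by a standard one. If it is adjacent to a switch, replace both adjacent arcs, and traverse the vertical segment in the direction required by assertion 2. Removing length $\ell$ lowers $I$ by at least $c\Lambda\ell$. A standard arc has potential at most $C\beta\Lambda$ everywhere, so inserting it raises $I$ by at most $C\beta\Lambda$. Minimality gives $\ell\le C\beta$.

Write $\nu=\nu_0+\nu_1+\nu_2+\nu_3$. The four terms come from the short arcs of type 0, the short arcs of type 1, the long arc and the vertical segments. For $i=0,1$, the measure $\nu_i$ is supported within $C\beta=Ch^2$ of $r_i$. With $\sigma=|r_1-r_0|/h$ we have

$$|\nu_3|=Sh\sigma,\qquad \sup_rJ(\nu_3,\delta_r)=O(1/\Lambda).$$

**Step 3: the leading order.** We have $|\nu_i|\ge m_i(a)-o(1)$ for $i\le2$, and $J(\nu_i,\nu_i)\ge|\nu_i|^2(\Lambda-C)$ for $i\le1$. Thus $I(\nu)\ge\Lambda(F(a)-o(1))$. Comparison with (4) gives

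$$a\to r_*,\qquad |\nu_i|\to m_i\quad(i=0,1,2).$$

Suppose the marks at some switch were in the wrong order. Then $|r_1-r_0|\le C\beta$, and $J(\nu_0,\nu_1)$ would contribute a further term of order $\Lambda$, contrary to (4). This proves assertion 2.

**Step 4: the distance between the sheets.** Keep $a$ fixed. Translate the short arcs of each type vertically so that $r_0$ and $r_1$ become $r_0'=a+0.005h$ and $r_1'=r_0'+\sigma_*h$. Adjust the vertical segments and use the standard long arc. Denote the new measures by primes.

The translations change length elements by factors $1+O(h)$. So for $i=0,1$ the masses $|\nu_i|$ change by $O(h)$, and $J(\nu_i,\nu_i)$ changes by $O(h\Lambda)$. Also $|\nu_2|\ge|\nu_2'|-O(h)$. Therefore

$$\Lambda'(|\nu|^2-|\nu'|^2)\ge2m\kappa(\sigma-\sigma_*)-o(1).$$

Moreover,

$$J(\nu_0,\nu_1)\ge|\nu_0||\nu_1|\log\frac1{\sigma+Ch},\qquad J(\nu_0',\nu_1')=m_0m_1\log\frac1{\sigma_*}+o(1).$$

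Let $m_+$ and $m_-$ be the larger and the smaller of $m_0,m_1$. Since $y(\sigma_*-y)>1/5$ on $[0.4,0.6]$,

$$J(\nu_0'+\nu_1',\nu_2')\le m_+m_2\log5+o(1),\qquad J(\nu_2',\nu_2')\le C_0 .$$

Insert these estimates into $I(\nu)\le I(\nu')$. We find first that $\sigma$ stays bounded away from $0$. Then, by the choice of $\kappa$,

$$m_0m_1\Big(\frac\sigma{\sigma_*}-1-\log\frac\sigma{\sigma_*}\Big)+J(\nu_0+\nu_1,\nu_2)\le m_+m_2\log5+C_0+o(1).\tag{5}$$

Both terms on the left are nonnegative. As $M\to\infty$ we have $m_\pm\sim M/\sqrt2$ and $m_2\to\sqrt2\,\pi$. So for large $M$, (5) forces $0.98<\sigma<0.995$. Since $r_R\ge a+h/2$, it follows that $r_1>r_0$. This proves assertion 1, and assertion 3 for the short arcs.

**Step 5: the long arc is trapped.** Put $y=(r-r_0)/h\in[-0.02,1]$ and $q(y)=|y||y-\sigma|$.

Suppose the long arc stayed in $\{y\le0.2\}$, where $q<0.16$. Then $J(\nu_0+\nu_1,\nu_2)\ge m_-m_2\log6$, which contradicts (5) for large $M$. So the arc attains every level with $0.15\le y\le0.2$.

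On this interval $q>1/9$, and $J(\nu_2,\delta_r)$ has average at most $C_0$. Hence the interval contains a Lebesgue point $\bar r$ of $V(r)=I(\nu,\delta_r)$ with

$$V(\bar r)\le w\{\Lambda'|\nu|+m_+\log9+C_0+o(1)\}.$$

Suppose that the long arc has $\max y>0.95$ or $\min y<0$. In both of these regions $q\le0.05$. The measure $\nu$ has no atoms, since $I(\nu)<\infty$. So around the extremum there are subarcs of arbitrarily small length $\ell>0$ whose two ends have the same level. The measure $\mu$ of such a subarc satisfies

$$I(\nu-\mu,\mu)\ge \ell w\{\Lambda'(|\nu|-\ell)+m_-\log19-o(1)\}.$$

Delete the subarc. At a point of the long arc with level $\bar r$, insert an arc with the same horizontal advance, whose level goes linearly to $\bar r+h\ell$ and back. Shifting the intervening part horizontally gives a configuration.

The inserted measure $\mu'$ is at most $(1+Ch)\ell$ times the uniform probability measure on $[\bar r,\bar r+h\ell]$. The change in $I$ is at most

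$$2I(\nu,\mu')+I(\mu')-2I(\nu-\mu,\mu).$$

Divide by $2\ell w$ and let $\ell\to0$ with $b$ fixed. Since $I(\mu')=O(\ell^2\log(1/\ell))$, the upper limit is at most

$$m_+\log9-m_-\log19+C_0+o(1).$$

This is negative for large $M$ and $b$, contradicting minimality. So the long arc lies in $\{0\le y\le0.95\}$. ∎

**From now on $M$ and $b$ are fixed**, and constants may depend on them.

## 4. A class of symmetric unknots

Let $\gamma$ be a path with $X(0)=O$ and $X(1)=R_n+(2\pi,0)$. Its $2n$ images in $S^3$ under $D_n$ join up to form a closed curve $K(\gamma)$. When $K(\gamma)$ is embedded, the interior of $\gamma$ avoids all axes, since a point on an axis would be a double point.

### Gauges

Put $\delta=\beta/1000$. Let $x:[0,T]\to\mathbb R^2$ parametrize the itinerary by Euclidean arclength, with $j$-th vertex $x(T_j)$. Define

$$\operatorname{err}(\gamma)=\inf_\tau\ \max|X-x\circ\tau|,$$

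where $\tau$ runs over the continuous nondecreasing surjections $[0,1]\to[0,T]$. This quantity is continuous under uniform convergence. We call $\tau$ a *gauge* if $\max|X-x\circ\tau|<2\delta$.

Any two gauges satisfy $|\tau-\tau'|<20\delta$. To see this, note that $|x\circ\tau-x\circ\tau'|<4\delta$, and consider the first time at which, say, $\tau'-\tau=20\delta$. At that time $\tau<T_j<\tau'$ for some $j$. At an earlier time with $\tau'=T_j$, both values lay on one edge, so $\tau>T_j-4\delta$. This persists by monotonicity. It follows that $\tau'<T_j+8\delta$, a contradiction.

### Linking invariants

Suppose that $K(\gamma)$ is embedded and that $\tau$ is a gauge. Take $n$ so large that $|P_n-P|$ and $|R_n-R|$ are less than $\delta$. For $0<j<N$ put

$$U_j=\tau^{-1}[T_j-\beta/3,\ T_j+\beta/3].$$

On $U_j$, let $(\rho_j,\theta_j)$ be continuous polar coordinates of $X$ about the axis belonging to $x_j$. Here $P$ and $R$ are replaced by $P_n$ and $R_n$.

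We call $\gamma$ *normalized* if each $\theta_j$ can be chosen with values in $(-\pi/4,7\pi/4)$ at both ends of $U_j$. We then make this choice. The directions of the edges are multiples of $\pi/2$, and $\tau$ is monotone. Hence $\theta_j\in(-\pi/8,13\pi/8)$ wherever $\rho_j\ge\beta/10$.

For distinct $i,j$ in a common family and an integer $k\ge1$, define on $U_i\times U_j$

$$\Psi_{ijk}(s,t)=\big(\rho_i(s)-\rho_j(t),\ \theta_i(s)-\theta_j(t)-2\pi k\big).$$

At a zero we have $\rho_i=\rho_j<\beta/10$, so zeros avoid the boundary of the rectangle. At a zero we also have $r(s)\ne r(t)$, because $K(\gamma)$ is embedded. So the Brouwer degree

$$\lambda_{ijk}=\deg\big(\Psi_{ijk},\ \{r(s)>r(t)\},\ 0\big)$$

is defined. It is the signed count of overcrossings of two lifted pieces of $\gamma$ in the infinite cyclic cover around the axis.

A change of gauge alters $U_j$ only where $\rho_j>\beta/4$. So normalization and the numbers $\lambda_{ijk}$ do not depend on the gauge. They are also locally constant, in the uniform topology, among paths with $K(\gamma)$ embedded.

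### The class

Let $\mathcal C(n,Q)$ be the set of paths $\gamma$ as above such that $K(\gamma)$ is an **unknot** of finite energy and:

* **(C1)** $\operatorname{err}(\gamma)\le\delta$.
* **(C2)** For some $a$, the level lies in $[a,a+h]\subset[\pi/8,3\pi/8]$, and $r\ge a+h/2$ wherever $\psi>\beta/2$.
* **(C3)** $\gamma$ is normalized, and $\lambda_{ijk}\ne0$ for all $1\le k\le Q$ and all ordered pairs $i\ne j$ in a common family.

Conditions (C1) and (C2) are closed under uniform convergence. We call any path *interior* if it satisfies them strictly. This means that $\operatorname{err}(\gamma)<\delta$ and that, for some permitted $a$, we have $a<r<a+h$ everywhere and $r>a+h/2$ wherever $\psi\ge\beta/2$. This is an open condition. By Proposition 1, **every minimizing configuration is interior**: take $a=r_0-0.002h$.

**Proposition 2.** *Let $\gamma_n\in\mathcal C(n,Q_n)$ be constant-speed paths, with $n,Q_n\to\infty$ and $E(K(\gamma_n))\le Cn^2$. Then a subsequence converges uniformly to a path $\gamma$ with*

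$$\liminf\frac{E(K(\gamma_n))}{(2n)^2}\ \ge\ I(\nu_\gamma)\ \ge\ I_* .$$

*If $I(\nu_\gamma)=I_*$, then $\gamma$ is a minimizing configuration.*

*Proof.* Let $\chi_t(s)=\min(s^{-2},t^{-2})$. The function $s^{-2}-\chi_t(s)$ is nonincreasing, and $|x-y|\le d_K(x,y)$. So a curve of length $L$ satisfies

$$E(K)\ge\iint\chi_t(|x-y|)\,ds_x\,ds_y-\frac{4L}t .\tag{6}$$

With $t=2$ this gives $E\ge L^2/4-2L$. Hence the $\gamma_n$ have bounded length.

Pass to a subsequence along which the paths, their measures, the numbers $a$ and the intervals $U_j$ all converge. The limit of the measures $\nu_{\gamma_n}$ dominates $\nu_\gamma$. In (6), let $n\to\infty$ using equidistribution, and then let $t\to0$. This gives the first inequality.

Next fix $\varepsilon>0$ and cut $\gamma_n$ into $O(1/\varepsilon)$ pieces of horizontal length at most $\varepsilon/4$. This shows that the values of $\theta_i$ on $\{\rho_i\ge\varepsilon\}$ are covered by $O(1/\varepsilon)$ unit intervals. So $\Psi_{ijk}$ has a zero with $\rho_i\ge\varepsilon$ for at most $O(\varepsilon^{-2})$ values of $k$. Since $Q_n\to\infty$, condition (C3) eventually provides a zero with $\rho_i=\rho_j<\varepsilon$ and $r(s)>r(t)$.

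In the limit, each ordered pair $i\neq j$ in a family therefore has times $s\in U_i$ and $t\in U_j$ with

$$X(s)=x_i,\qquad X(t)=x_j,\qquad r(s)\ge r(t).\tag{7}$$

Let $s_j$ and $t_j$ be the first and last times in $U_j$ at which $X=x_j$. Put

$$r_\bullet=\min_{j\in\mathcal F_\bullet}\ \max_{[s_j,t_j]}r .$$

By (7), this level is attained on $[s_j,t_j]$ for every $j\in\mathcal F_\bullet$. By (C2), $r_R\ge a+h/2$.

Define $X^*$ to equal $x_j$ on $[s_j,t_j]$. On each complementary interval, $X$ travels from one vertex to the next. There let $X^*$ run along that edge with speed a constant multiple of $|\phi'|$ or of $|\psi'|$, according to the type of the edge. The multiple is at most $1$.

Then $\gamma^*=(X^*,r)$ is a configuration and $\nu_{\gamma^*}\le\nu_\gamma$. Equality of these measures forces $X^*=X$. Strict monotonicity of $I$ finishes the proof. ∎

## 5. Unknots of nearly minimal energy

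**Proposition 3.** *For every $Q$ and every $\varepsilon>0$, and all sufficiently large $n$, there is $\gamma_n\in\mathcal C(n,Q)$ with $E(K(\gamma_n))\le(2n)^2(I_*+\varepsilon)$.*

*Proof.* Start with a minimizing configuration. Let $z_-,z_0,z_+$ be the levels $r_0+0.96h$, $r_0+0.965h$ and $r_0+0.97h$. By Proposition 1, all arcs of type 0 lie below $z_-$, and all arcs of type 1 lie above $z_+$.

**Step 1: polygonal arcs.** Divide the level range of each arc into intervals $Y$ of length at most $t$, with its end levels among the division points. The arc crosses $Y$ at least $c_Y$ times, where $c_Y=1$ if $Y$ lies between the end levels and $c_Y=2$ otherwise.

Replace the arc by a polygon that crosses each $Y$ exactly $c_Y$ times. Divide the horizontal advance formerly made in $Y$ equally among these crossings. By the triangle inequality, the new measure on $Y$ is at most $1+Ct$ times the uniform measure with the old mass.

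By (1), the average of $G$ over a product $Y\times Y'$ is at most a constant times its value at any point of that product. Dominated convergence shows that the new value of $I$ has upper limit at most $I_*$ as $t\to0$.

After a small perturbation, each arc is a piecewise linear graph over its edge with no horizontal segment, and $I<I_*+\varepsilon/2$. We may also assume that the two ends of the path have levels different from $r_1$ and $r_R$.

**Step 2: a model space.** Let $d>0$ be small. In coordinates $(\xi,\eta,r)$, consider the regions

$$A_-=\{\xi\in\mathbb R/2\pi\mathbb Z,\ 0<\eta<1,\ 0\le r\le z_-\},$$

$$A_0=\{0<\xi,\eta<d,\ z_-\le r\le z_+\},$$

$$A_+=\{0<\xi<1,\ 0<\eta<\beta,\ z_+\le r\le 3\pi/8\},$$

and the boxes

$$B_0=\{|\xi|<d,\ |\eta|<1,\ |r-r_0|<d\},$$

$$B_P=\{|\xi-\beta|<d,\ |\eta-1|<\tfrac12,\ |r-r_P|<d\}.$$

Define $B_1$ and $B_R$ in the same way, with $\xi$ and $\eta$ exchanged and with levels $r_1$ and $r_R$. Each box has a half-turn about its vertical centre line.

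Map the union of these sets to $S^3$ by

$$\Phi_n(\xi,\eta,r)=(f_n(r)\xi,\ g_n(r)\eta,\ r).$$

Here $(f_n,g_n)$ equals $(1,\pi/n)$ for $r\le z_-$, equals $(\pi/n,\pi/n)$ at $z_0$, equals $(\pi/n,1)$ for $r\ge z_+$, and is affine in between.

At each level, $\Phi_n$ maps $A=A_-\cup A_0\cup A_+$ into a fundamental domain of $D_n$. The only identifications that $D_n$ makes in the model are therefore the half-turns in the boxes about the true axes. In model coordinates these axes converge to the centre lines. This gives:

> **(∗)** Let $Z$ be a compact subset of the model whose part in each box is disjoint from its image under the half-turn of that box. Then, for large $n$, the $2n$ images of $\Phi_n(Z)$ under $D_n$ are pairwise disjoint.

**Step 3: a ribbon.** The short edges other than the first, second and last are paired by the symmetry of the word $OW|\overline WO$.

Compress the graphs from Step 1 horizontally by $O(d)$ so that they end on the walls of the boxes. Leave the two ends of the whole path on the centre lines. Place each short arc of type 0 in its own plane $\eta=\text{const}\in(\frac12,1)$, and each arc of type 1 in its own plane $\xi=\text{const}\in(\frac12,1)$. Put paired arcs in adjacent planes, and join their corresponding points by segments. Each pair then bounds an embedded strip, and these strips are disjoint.

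Place the three unpaired arcs in increasing order of $\xi$, and join them inside $B_R\cap A$ and $B_1\cap A$. After tilting them slightly, we obtain an arc $\omega$ in $A_+$ from $(\xi,\eta)=(0,0)$ to $(1,\beta)$, along which $\xi$ strictly increases. For each $n$, move its last endpoint by $o(1)$ onto the true axis. Along the orbit of $\Phi_n(\omega)$, the angle $\phi$ increases strictly and goes around exactly once. This orbit is a closed braid with one strand, and hence an unknot.

Place the long arc in the plane $\eta=\frac14$, over $2d\le\xi\le2\pi-2d$. Close it up by a V-shaped notch of depth $4d$, which passes below $B_0$. The part of this plane below the resulting closed curve misses all strips and boxes. Under $\Phi_n$ it becomes a **disc**, because the $\phi$-circle collapses to a point at $r=0$.

Now join $\omega$, the strips and this disc, in the order of the itinerary, by thin disjoint polygonal bands in $A$. The first band starts on $\omega$ in $B_1$. The bands lie in the boxes, with two exceptions. At a switch, the band runs from $B_0$ to $B_1$: it is vertical in $A_0$, has $0<\xi<d$ below $A_0$, and has $0<\eta<d$ above $A_0$. The last band descends from $B_0$ to the notch.

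The union $\Delta$ of the bands, strips and disc maps to an embedded disc, which meets $\omega$ in an arc of its boundary. Let $\hat\gamma$ be obtained from $\omega$ by replacing this arc with the rest of that boundary. With half twists in the bands where necessary, $\hat\gamma$ runs through our arcs in the order of the itinerary.

**Step 4: clasps.** At this stage, all pieces of $\Phi_n\hat\gamma$ belonging to one family lie over a common open half-plane through their axis. So the path is normalized, and every $\lambda_{ijk}$ vanishes.

For each ordered pair of bands meeting a common box, including a band paired with itself, choose one such box. For each $k=1,\dots,Q$, push a thin finger of the first band $k$ times around the centre line inside that box. Then push the tip of the finger once across the second band. Each edge of the first band crosses each edge of the second exactly once, with angle difference $2\pi k$.

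Index $1$ belongs to the single strand of $\omega$ in $B_R$. Treat it in the same way, by pushing fingers of every band in $B_R$ across it, with windings $\pm1,\dots,\pm Q$.

During these homotopies, $\lambda_{ijk}$ changes only when pieces $i$ and $j$ collide with angle difference $2\pi k$. A transverse collision changes it by $\pm1$. Each triple in (C3) has exactly one such collision, so it ends with $\lambda_{ijk}=\pm1$.

By general position, the cores of the bands and the strands of $\omega$ in the boxes can be kept disjoint from their half-turn images and from the centre lines. We then make the bands thin enough. Thus $\Delta$ remains embedded, and (∗) applies to $\Delta\cup\omega$ away from the two ends of $\omega$. Near those ends, the images of $\omega$ meet only on the axes.

Put $\gamma_n=\Phi_n\hat\gamma$. The curve $K(\gamma_n)$ is isotopic, across $2n$ disjoint discs, to the orbit of $\Phi_n(\omega)$. **So $K(\gamma_n)$ is an unknot.**

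We take the pattern in each box to be an affine rescaling of a pattern that is independent of $d$ and has no horizontal segment. As $n\to\infty$, the polygons $\gamma_n$ converge to a polygon $\gamma_\infty$. Its *lower* segments lie in $\{\psi=0,\ r\le z_0\}$, and its *upper* segments lie in $\{\phi\equiv0,\ r\ge z_0\}$.

As $d\to0$, the density of $\nu_{\gamma_\infty}$ stays bounded and converges in $L^1$ to the density from Step 1. Fix $d$ so small that $I(\nu_{\gamma_\infty})<I_*+\varepsilon$ and $\gamma_\infty$ is interior.

Finally, perturb the vertices of the model, keeping the segments in $A_0$ vertical. We arrange that no segment of $\gamma_\infty$ is horizontal or vertical. We also arrange that no two lower segments, and no two upper segments, have equal or opposite slopes. The model is now fixed.

**Step 5: the energy.** Let $e,e'$ be segments of $\gamma_n$, and let $g$ be a map $X\mapsto\pm X+\lambda$ with $\lambda\in L_n$. For large $n$, three facts hold.

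(a) The lines of $e$ and $ge'$ make an angle bounded away from zero, unless $e=e'$ and $g$ is a translation. This follows from the choice of slopes.

(b) Unless $e$ and $ge'$ are equal or adjacent on the knot, their distance is at least $c/n$. Indeed, they are separated by a fixed amount in the model, and $\Phi_n$ contracts distances by a factor of at most $Cn$.

(c) For $t\le1$, at most $C(1+nt)$ elements $g$ satisfy $\operatorname{dist}(e,ge')\le t$. To see this for two lower segments, note that $\psi=O(1/n)$ on both. So the $\psi$-component of $\lambda$ is $O(t+1/n)$. It is a multiple of $2\pi/n$, and each value allows boundedly many $g$. Two upper segments are treated in the same way using $\phi$. For a lower and an upper segment, the nearby points lie within $t$ of level $z_0$, where again $\psi=O(t+1/n)$.

Round the corners of $K(\gamma_n)$ equivariantly at scale $n^{-4}$. By (b), this preserves the knot type and (C1)–(C3), so now $\gamma_n\in\mathcal C(n,Q)$. By (a), each of the $O(n)$ pairs of equal or adjacent segments contributes $O(\log n)$ to $E$. For the remaining pairs, rounding changes the total by $o(n^2)$, and we use

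$$|x-y|^{-2}\le\chi_t(|x-y|)+|x-y|^{-2}\,\mathbf 1_{\{|x-y|<t\}}.$$

By equidistribution, the first term contributes at most $(2n)^2(I(\nu_{\gamma_\infty})+o(1))$.

For the second term, fix $e$ and $e'$. Two transverse segments at distance $s$ contribute at most $C\log(2/s)$. By (b) and (c), the sum of these contributions over $g$ is at most $C(nt\log(1/t)+\log n)$.

The segments $e$ and $e+\lambda$ are parallel and not horizontal, so they contribute at most $C/|\lambda|$. They contribute only if $|\lambda|\le Ct$. By (2), the sum of these contributions is at most $Cnt$.

Multiplying by $2n$ and summing over the finitely many pairs $e,e'$ gives

$$\limsup_{n\to\infty}\frac{E(K(\gamma_n))}{(2n)^2}\le I(\nu_{\gamma_\infty})+Ct\log\frac1t .$$

Letting $t\to0$ finishes the proof. ∎

## 6. Proof of the Theorem

**The constraints are inactive at low energy.** There exist $\varepsilon_0>0$ and $Q$ such that, for all large $n$,

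$$\gamma\in\mathcal C(n,Q),\quad E(K(\gamma))\le(2n)^2(I_*+2\varepsilon_0)\quad\Longrightarrow\quad\gamma\text{ is interior}.\tag{8}$$

Otherwise there would be non-interior paths with $n,Q\to\infty$ and $\limsup E/(2n)^2\le I_*$. By Proposition 2, a subsequence would converge uniformly to a minimizing configuration. This is impossible, since that configuration is interior and being interior is an open condition.

Fix these $\varepsilon_0$ and $Q$. By Proposition 3, for all large $n$,

$$\inf_{\mathcal C(n,Q)}E\le(2n)^2(I_*+\varepsilon_0).\tag{9}$$

**The infimum is attained.** Fix such an $n$ and take a minimizing sequence of constant-speed paths. Their lengths are bounded by (6), and the knots are uniformly bi-Lipschitz by (F2). So a subsequence converges uniformly to a path $\gamma$ with $K=K(\gamma)$ embedded. By Fatou's lemma, $E(K)$ is at most the infimum. Conditions (C1)–(C3) pass to the limit.

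It remains to see that $K$ is an unknot. By (F2) it is tame, so it is the core of a solid torus $H$. A late term $K'$ of the sequence lies inside $H$ with winding number one. By homology, $\pi_1(\partial H)$ injects into $\pi_1(H\setminus K')$. If $K$ were knotted, $\pi_1(\partial H)$ would also inject into the fundamental group of the exterior of $H$. By van Kampen's theorem, $\pi_1(S^3\setminus K')\cong\mathbb Z$ would then contain $\mathbb Z^2$, which is absurd.

Thus $\gamma$ minimizes $E$ in $\mathcal C(n,Q)$. Put $K_n=K(\gamma)$. By (8) and (9), $\gamma$ is interior.

**Criticality.** Let $\Gamma:\mathbb R/2n\mathbb Z\to S^3$ be the constant-speed parametrization of $K_n$. The group $D_n$ acts on the parameter circle by isometries, and $\Gamma$ is equivariant. For $Y\in H^{3/2}\cap W^{1,\infty}$ with $Y\perp\Gamma$, put

$$\Gamma_t=\frac{\Gamma+tY}{|\Gamma+tY|},\qquad \mathcal L(Y)=\frac d{dt}\Big|_{t=0}E(\Gamma_t).$$

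By (F1) and (F3), $\mathcal L$ is a well-defined linear functional. It is invariant under $Y\mapsto g\,Y\circ g^{-1}$ for $g\in D_n$.

Suppose that $Y$ is invariant. Then $\Gamma_t$ is equivariant. For small $t$ it is an unknot: a small Lipschitz perturbation of a bi-Lipschitz curve extends to a small Lipschitz perturbation of the identity of space. Its fundamental arc satisfies (C1) and (C2) because $\gamma$ is interior, and it satisfies (C3) by local constancy. Hence $\mathcal L(Y)=0$.

Averaging over $D_n$ gives $\mathcal L(Y)=0$ for every $Y$. So $K_n$ is critical, and by (F3) it is real analytic. This proves assertion 1.

**Energy bounds.** Every path in $\mathcal C(n,Q)$ has length at least $2\pi\sin(\pi/8)>2$. By (6), the energy of its knot is at least $4n^2-8n$. Together with (9), this proves assertion 2.

**The barrier.** Consider a smooth isotopy through $D_n$-invariant knots that starts at $K_n$ and has energy at most $(2n)^2(I_*+2\varepsilon_0)$ throughout. The fixed points of the half-turns on the knot move continuously, and hence so does the fundamental arc.

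The set of times at which this arc belongs to $\mathcal C(n,Q)$ is closed. By (8) it is also open. So the whole isotopy stays in the class. It cannot reach a round circle, whose energy is $4$.

By (9), any invariant isotopy to a round circle must therefore exceed the energy $E(K_n)+4\varepsilon_0n^2$. This proves assertion 3. ∎
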